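\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\poly}{poly}
\algrenewcommand{\algorithmicrequire}{\textbf{Input:}}
\algrenewcommand{\algorithmicensure}{\textbf{Output:}}

\title{A deterministic $e^{O(n/\log n)}$ approximation for the permanent of a nonnegative matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We approximate the permanent of a nonnegative $n\times n$ matrix within a factor $(1+\eps)^n$, deterministically, in $2^{O(1/\eps)}n^{O(1)}$ operations. In particular, the factor $e^{O(n/\log n)}$ is attainable in strongly polynomial time. For fixed $\eps$, we also attain the factor $(1+\eps)^n$ in polynomial time for the multilinear coefficient of a stable polynomial, and hence for mixed discriminants.
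\end{abstract}

\maketitle

\section{Introduction}

The permanent of a matrix $A\in\R_{\ge0}^{n\times n}$,
\[
 \per A=\sum_{\sigma\in S_n}\prod_{i=1}^nA_{i,\sigma(i)},
\]
is the partition function of perfect matchings in the complete bipartite graph with edge weights $A_{ij}$. Its exact evaluation is $\#\mathrm P$-hard~\cite{Valiant}. With randomness it can be approximated to any relative accuracy in polynomial time~\cite{JSV}, and it is not known whether the randomness can be removed.

Deterministic polynomial-time algorithms have therefore been compared by their approximation factors. The factor $e^n$ of Linial, Samorodnitsky, and Wigderson~\cite{LSW} was lowered to $2^n$ in~\cite{GS14}, to $2^{n/2}$ in~\cite{AR}, and to $(\sqrt2-\delta)^n$ in~\cite{Anari,NP}. Two independent works then reached the factor $(1+\eps)^n$. Dong and Jain~\cite{DJ} use $n^{O(\eps^{-2}\log^3(2/\eps))}$ operations, and remark that this can be reduced to $n^{O(\eps^{-1}\log^2(2/\eps))}$. Kudria, Luo, and Majid~\cite{KLM} use time $2^{O(\eps^{-1}\log^2(2/\eps))}$ times a polynomial in the input length. This gives
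\[
 \exp\!\left(O\!\left(\frac{n(\log\log n)^2}{\log n}\right)\right),
\]
the best factor previously known in polynomial time. For matrices with a bounded number of nonzero entries in each row and column, they save one factor $\log\log n$.

We remove both of these factors, for all matrices.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, on input $A\in\R_{\ge0}^{n\times n}$ and $0<\eps\le1$, uses $2^{O(1/\eps)}n^{O(1)}$ arithmetic operations and comparisons and outputs $Q$ with
\[
 \per A\le Q\le(1+\eps)^n\per A.
\]
In particular, for every fixed $\gamma>0$, the permanent can be approximated within a factor $e^{\gamma n/\log n}$ in deterministic strongly polynomial time.
\end{theorem}

Most of the proof uses only the stability of $\prod_i(Ax)_i$. For a homogeneous polynomial $p$ of degree $n$ in $n$ variables, let $c(p)$ be the coefficient of $x_1\cdots x_n$.

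\begin{theorem}\label{thm:stable}
Let $p$ be a homogeneous stable polynomial of degree $n\ge2$ in $n$ variables, with nonnegative integer coefficients and $p(\one)\le2^L$, where $L\ge1$. Given $0<\eps\le1$ and an oracle for the values of $p$ at rational points, one can deterministically compute $Q$ with
\[
 c(p)\le Q\le(1+\eps)^nc(p)
\]
in time $n^{O(\eps^{-2})}L^{O(1)}$.
\end{theorem}

If $A_1,\dots,A_n$ are rational positive semidefinite $n\times n$ matrices, then $\det(\sum_jx_jA_j)$ is stable or zero, and its coefficients are nonnegative. After clearing denominators, Theorem~\ref{thm:stable} approximates their mixed discriminant within $(1+\eps)^n$. To our knowledge, the best earlier deterministic factor for this problem was $e^{(1-o(1))n}$~\cite{GS02,Gurvits}.

\begin{remark}
Theorem~\ref{thm:main} does not give a polynomial-time approximation scheme, and there is a concrete obstacle to improving its order. Suppose that a factor $e^{o(n/\log n)}$ were attainable in polynomial time. Fix $\gamma>0$ and run that algorithm on a block-diagonal matrix made of $\lceil2^{\gamma n}\rceil$ copies of $A$. This determines $\log\per A$ up to $o(1)$ in time $2^{O(\gamma n)}$ times a polynomial in the input length. We know of no deterministic algorithm which does this for every $\gamma>0$.
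\end{remark}

\subsection{Computational model}

In Theorem~\ref{thm:main}, as in~\cite{LSW,DJ}, the four arithmetic operations and comparisons each cost one step. On rational input, every number that we compute has bit length at most $2^{O(1/\eps)}$ times a polynomial in the input length. For $\eps=\min\{1,\gamma/\log n\}$, both this bound and the number of steps are polynomial, which is what we mean by strongly polynomial. In Theorem~\ref{thm:stable}, time counts bit operations and oracle calls.

\subsection{Related work}

Gamarnik and Katz~\cite{GK} approximated the permanents of bounded-degree expanders by sums over all matchings. The papers \cite{DJ} and~\cite{KLM} make this idea work for every matrix, by choosing new edge weights through convex optimization. We follow the plan of Dong and Jain, who rescale rows and columns and minimize a convex polynomial approximation to the logarithm of the matching partition function. They obtain convexity by adding a regularizer which dominates the Hessian of the approximation error. Kudria, Luo, and Majid reweight individual edges and evaluate the partition function by correlation decay. They prove that weights summing to at most $\Lambda$ at each vertex suffice for a factor $e^{O(n/\sqrt\Lambda)}$. Theorem~\ref{thm:scaling} below is a counterpart of that bound for stable polynomials.

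The capacity method of Gurvits~\cite{Gurvits} approximates $c(p)$ within $e^n$, and it is the model for our proof of Theorem~\ref{thm:scaling}. The roots studied there are those of the mixed characteristic polynomial of Marcus, Spielman, and Srivastava~\cite{MSS}. We also rely on the convexity theorem of Bauschke, G\"uler, Lewis, and Sendov~\cite{BGLS} for hyperbolic polynomials. A randomized approximation scheme for mixed discriminants was recently given by Chen and Liu~\cite{CL}.

The power sums of the roots of a matching polynomial count tree-like walks~\cite{Godsil}. We evaluate them by a deletion recursion whose intermediate results are compressed. Compression of this kind appears in the representative weight functions of Lokshtanov, Saurabh, and Zehavi~\cite{LSZ}. Yin and Zhang~\cite{YZ} compress deletion recursions to remove degree restrictions from deterministic counting. Their compression is a greedy $L^2$ approximation, whereas plain rounding of coefficients is enough for us.

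\subsection{Notation and conventions}

Logarithms are natural, and $\log_+x=\max\{\log x,0\}$. Exponentials and quotients of vectors are coordinatewise, $\one$ is the all-ones vector, and $\mathbf e_v$ is a standard basis vector. For $S\subseteq[n]$ we put $x^S=\prod_{j\in S}x_j$ and $\partial^S=\prod_{j\in S}\partial_j$.

A polynomial is \emph{stable} if it does not vanish when all variables have positive imaginary part. It is \emph{real stable} if its coefficients are also real; in one variable, this means that it is real-rooted. A real stable polynomial remains real stable, or becomes zero, if we scale variables by positive numbers, fix a variable at a real value, or restrict to a real line with nonnegative direction vector~\cite{Wagner}.

Throughout, $G$ is the complete bipartite graph on $V=V_1\sqcup V_2$, with $|V_1|=|V_2|=n$. We regard an $n\times n$ matrix $w$ as a weighting of its edges, and set $w_{uv}=0$ for nonedges. We write $\deg_w(v)=\sum_uw_{uv}$ and $w^M=\prod_{e\in M}w_e$. For an induced subgraph $H$, we let $Z_H(w)$ be the sum of $w^M$ over all matchings $M$ of $H$. Heilmann and Lieb~\cite[Section~4]{HL} proved that, for positive $w$, the polynomial
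\[
 \mu_w(x)=\sum_{M}(-1)^{|M|}w^M\prod_{v\text{ not covered by }M}x_v
\]
is real stable, and that
\begin{equation}\label{eq:HL}
 Z_G(tw)=\prod_{i=1}^n\bigl(1+t\lambda_i(w)\bigr),\qquad
 0<\lambda_i(w)\le4\max_v\deg_w(v).
\end{equation}
We call the $\lambda_i(w)$ the \emph{roots} of $w$. Their product is $\per w$.

\subsection{Proof overview}

Let $C$ be a positive matrix. For $\theta\in\R^V$, define its scaling $w_\theta$ by $(w_\theta)_{uv}=C_{uv}e^{\theta_u+\theta_v}$. Then
\[
 \log\per C=\sum_i\log\lambda_i(w_\theta)-\sum_v\theta_v.
\]
We replace the logarithm on the right by a polynomial $q\ge\log$ of degree $O(k)$, where $k$ has order $1/\eps$. This gives an upper bound $\Phi(\theta)$ on $\log\per C$ which depends only on $O(k)$ power sums of the roots. The algorithm minimizes $\Phi$.

\medskip
\paragraph{\bf Convexity}
An approximation to the logarithm of the matching partition function with error $\eps n$, as used in~\cite{DJ,KLM}, needs degree or recursion depth at least of order $\eps^{-1}\log(1/\eps)$ in those analyses. We avoid the logarithm by not asking $\Phi$ to be close to any partition function. Instead, we show that $\sum_if(\lambda_i(w_\theta))$ is convex in $\theta$ \emph{whenever} $f(\lambda)$ is a convex function of $\log\lambda$. This is the main new ingredient. It follows from a theorem about arbitrary real stable polynomials, proved in Section~\ref{sec:convexity}, and it lets us build $q$ from a Jackson kernel.

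\medskip
\paragraph{\bf Choice of scaling}
Our polynomial satisfies $q(\lambda)-\log\lambda\le\log(1+O(k^{-2})/\lambda)$ on $(0,1]$. In Section~\ref{sec:scaling} we find a scaling with bounded roots for which $\sum_i\log(1+s/\lambda_i)=O(n\sqrt s)$. Taking $s$ of order $k^{-2}$ shows in Section~\ref{sec:surrogate} that $\inf\Phi\le\log\per C+O(n/k)$.

\medskip
\paragraph{\bf Power sums}
The other logarithm in~\cite{KLM} comes from a recursion whose branching factor is polynomial in $1/\eps$. We instead store each quantity in the recursion as a multilinear polynomial in the indicators of the deleted vertices. These polynomials have coefficient sum $2^{O(k)}$, so rounding their coefficients makes them sparse. Only $O(k)$ vertices are ever deleted, so each evaluation sees only $2^{O(k)}$ of the rounding errors. This is carried out in Section~\ref{sec:powers}.

\section{A convexity theorem for stable polynomials}\label{sec:convexity}

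Let $P\in\R[x_1,\dots,x_N]$ be real stable. For $\theta\in\R^N$, the polynomial $t\mapsto P(te^\theta)$ is nonzero and real-rooted. Let
\[
 J_P(\theta)=\frac1{2\pi}\int_0^{2\pi}\log\bigl|P(e^{i\alpha}e^\theta)\bigr|\,d\alpha
\]
be its logarithmic Mahler measure, which is continuous in $\theta$. By Jensen's formula,
\begin{equation}\label{eq:jensen}
 J_P(\theta)=\log|a_0|+\sum_j\log_+|t_j|
 \qquad\text{if}\qquad P(te^\theta)=a_0\prod_j(t-t_j).
\end{equation}

\begin{theorem}\label{thm:convexity}
For every real stable $P$, the function $J_P$ is convex on $\R^N$.
\end{theorem}

\begin{remark}
For $P(x)=\det(I-B\operatorname{diag}(x))$ with $B$ positive semidefinite, this is a classical log-majorization inequality for products of matrices; see~\cite{Bhatia}. Our proof needs no determinantal representation.
\end{remark}

We use the following form of~\cite[Corollary~3.3]{BGLS}, which states that the sum of the $j$ largest eigenvalues with respect to a hyperbolic polynomial is convex. It is obtained by applying that result to the homogenization of $R$.

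\begin{lemma}[\cite{BGLS}]\label{lem:BGLS}
Let $R\in\R[s,\zeta]$ have total degree $d$ and a nonzero coefficient of $s^d$. Suppose that $R(\cdot,\zeta)$ is real-rooted for every real $\zeta$. Then the sum of its $j$ largest roots is convex in $\zeta$, and the sum of its $j$ smallest roots is concave.
\end{lemma}

Lemma~\ref{lem:BGLS} concerns translations of the variables, while Theorem~\ref{thm:convexity} concerns dilations. We pass from one to the other through the identity $4x=(x+1)^2-(x-1)^2$. The vector fields $(x\pm1)^2\,d/dx$ become translations after M\"obius changes of variable, and the second derivative of $J_P$ turns out to be linear in the vector field.

\begin{lemma}\label{lem:second}
Let $P$ be real stable with $P(\one)P(-\one)\ne0$, and let $h\in\R^N$. Then $\zeta\mapsto J_P(\zeta h)$ is smooth near $0$, and its second derivative at $0$ is nonnegative.
\end{lemma}

\begin{proof}
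The polynomial $P(t\one)$ is real-rooted, so there is $r\in(0,1)$ such that it has no zero with $r\le|t|\le1$. This gives smoothness. Define the rational functions
\[
 \phi(t)=\sum_vh_v^2\,(\partial_v\log P)(t\one),\qquad
 \psi(t)=\sum_{u,v}h_uh_v\,(\partial_u\partial_v\log P)(t\one).
\]
The second derivative of $\log P(te^{\zeta h})$ at $\zeta=0$ is $t\phi+t^2\psi$. We average over the unit circle and move the contour to $|t|=r$, obtaining
\begin{equation}\label{eq:J''}
 \frac{d^2}{d\zeta^2}J_P(\zeta h)\Big|_{\zeta=0}
 =\frac1{2\pi i}\oint_{|t|=r}(\phi+t\psi)\,dt.
\end{equation}
The right side is real because $\phi$ and $\psi$ have real coefficients.

Fix $\sigma\in\{-1,1\}$, let $\Delta_v$ be the degree of $P$ in $x_v$, and put
\[
 \widetilde P(y)=\Bigl(\prod_vy_v^{\Delta_v}\Bigr)P(\sigma-1/y_1,\dots,\sigma-1/y_N),
 \qquad R(s,\zeta)=\widetilde P(s\one+\zeta h).
\]
The map $y\mapsto\sigma-1/y$ preserves the upper half-plane, so $\widetilde P$ is real stable. Its only term of top degree is $P(\sigma\one)\prod_vy_v^{\Delta_v}$. Thus $R$ satisfies the hypotheses of Lemma~\ref{lem:BGLS}.

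The substitution $s=1/(\sigma-t)$ maps $\{|t|\le r\}$ onto a disk $D$ which does not contain $0$. The nonzero roots of $R(\cdot,0)$ are the images of the roots of $P(t\one)$. The interval $(-1,1)$ is mapped onto $(\frac12,\infty)$ if $\sigma=1$, and onto $(-\infty,-\frac12)$ if $\sigma=-1$. Hence the roots of $R(\cdot,0)$ in $D$ are its largest roots if $\sigma=1$ and its smallest roots if $\sigma=-1$. By continuity the same holds for $R(\cdot,\zeta)$ when $\zeta$ is small. Let
\[
 S_\sigma(\zeta)=\frac1{2\pi i}\oint_{\partial D}s\,\partial_s\log R(s,\zeta)\,ds
\]
be the sum of the roots in $D$. Lemma~\ref{lem:BGLS} gives $S_1''(0)\ge0\ge S_{-1}''(0)$.

To compute these derivatives, note that $x_v=\sigma-1/(s+\zeta h_v)$ has first derivative $h_v(t-\sigma)^2$ and second derivative $2h_v^2(t-\sigma)^3$ at $\zeta=0$. Therefore
\[
 \partial_\zeta^2\log R(s,0)
 =(t-\sigma)^4\psi+2(t-\sigma)^3\phi-(t-\sigma)^2\sum_v\Delta_vh_v^2.
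\]
Integrate by parts and substitute $ds=dt/(t-\sigma)^2$. The last term becomes a constant, whose integral vanishes, and so
\[
 S_\sigma''(0)=-\frac1{2\pi i}\oint_{\partial D}\partial_\zeta^2\log R(s,0)\,ds
 =-\frac1{2\pi i}\oint_{|t|=r}\bigl((t-\sigma)^2\psi+2(t-\sigma)\phi\bigr)\,dt.
\]
It follows that the right side of~\eqref{eq:J''} equals $\frac14\bigl(S_1''(0)-S_{-1}''(0)\bigr)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convexity}]
Let $f$ be the restriction of $J_P$ to a line. We claim that, near each point, $f$ has a smooth minorant which agrees with $f$ at that point and has nonnegative second derivative there. This implies convexity. Indeed, if $f$ were not convex, then for some $\eta>0$ and some affine $\ell$, the function $f(\zeta)+\eta\zeta^2-\ell(\zeta)$ would have a local maximum. Replacing $f$ by its minorant at that point would give a local maximum with positive second derivative.

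After scaling the variables of $P$, we may assume that $f(\zeta)=J_P(\zeta h)$ and that the point is $\zeta=0$. Choose $r\in(0,1)$ such that $P(t\one)$ has no zero with $r\le|t|<1$, and let $N_\zeta(\rho)$ count the zeros of $P(te^{\zeta h})$ in $|t|<\rho$. For small $\zeta$ we have $N_\zeta(r)=N_0(r)$. Jensen's formula then gives
\[
 J_P(\zeta h)-J_P\bigl(\zeta h+(\log r)\one\bigr)
 =\int_r^1N_\zeta(\rho)\,\frac{d\rho}\rho\ge N_0(r)\log\frac1r,
\]
with equality at $\zeta=0$. Lemma~\ref{lem:second}, applied to $P(rx)$, proves the claim.
\end{proof}

\section{A scaling with few small roots}\label{sec:scaling}

In this section $p=\sum_\alpha p_\alpha x^\alpha$ is a homogeneous stable polynomial of degree $n$ in $n$ variables, and every $p_\alpha$ with $|\alpha|=n$ is positive. Put $c=c(p)$. For $a,b\in\R_{>0}^n$, define numbers $\lambda_i(a,b)$ by
\begin{equation}\label{eq:roots}
 \sum_{S\subseteq[n]}t^{n-|S|}\frac{\partial^Sp(a)}{b^Sp(a)}=\prod_{i=1}^n\bigl(t+\lambda_i(a,b)\bigr).
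\end{equation}
Setting $t=0$ gives
\begin{equation}\label{eq:product}
 c=p(a)\,b^{[n]}\prod_i\lambda_i(a,b).
\end{equation}
If $f$ is stable, then $\operatorname{Im}(\partial_jf/f)\le0$ whenever all variables have positive imaginary part. Hence $(y_j-\partial_j)f$ is stable, where $y_j$ is a new variable. It follows that
\[
 P(x,y)=\prod_{j=1}^n(y_j-\partial_j)\,p(x)
\]
is real stable. By homogeneity,
\begin{equation}\label{eq:P}
 P(ta,tb)=p(a)\,b^{[n]}\prod_i\bigl(t^2-\lambda_i(a,b)\bigr).
\end{equation}
This polynomial is real-rooted, so by~\eqref{eq:product} all $\lambda_i(a,b)$ are positive.

\begin{theorem}\label{thm:scaling}
For every $s>0$ there is $a\in\R_{>0}^n$ such that, for all $\beta\in[1,\infty)^n$,
\[
 \sum_i\log\left(1+\frac{s}{\lambda_i(a,\beta/a)}\right)\le\sqrt s\,\Bigl(n+\sum_j\beta_j\Bigr).
\]
\end{theorem}

For $\gamma\in\R_{\ge0}^n$, let
\begin{equation}\label{eq:Y}
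 Y(a,\gamma)=(-1)^nP(a,-\gamma/a)=\sum_\alpha p_\alpha a^{\alpha-\one}\prod_j(\gamma_j+\alpha_j).
\end{equation}
Then $Y(a,0)=c$, and \eqref{eq:roots} and~\eqref{eq:product} give
\begin{equation}\label{eq:Yroots}
 \log Y(a,s\beta)=\log c+\sum_i\log\left(1+\frac s{\lambda_i(a,\beta/a)}\right).
\end{equation}
The function $a\mapsto Y(a,s\one)$ is homogeneous of degree zero. Because of the terms $\alpha=n\mathbf e_j$, it tends to infinity with $\max_ja_j/\min_ja_j$. It therefore has a minimum $Y_*(s)$, attained at some point $a(s)$.

\begin{lemma}\label{lem:hole}
At $a=a(s)$ and $\gamma=s\one$, we have $\partial_{\gamma_j}\log Y\le s^{-1/2}$ for every $j$.
\end{lemma}

\begin{proof}
Let $f(x_j)$ be the polynomial obtained from $\prod_{l\ne j}(s/a_l+\partial_l)\,p(x)$ by setting $x_l=a_l$ for $l\ne j$. It has positive coefficients. Up to sign it is a real specialization of a real stable polynomial, so it is real-rooted and satisfies $ff''\le(f')^2$.

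As a function of $x=a_j$ and $\gamma_j$, we have $Y=\gamma_jf(x)/x+f'(x)$. Put $u=xf'(x)/f(x)\ge0$. At the minimum, the derivative of $Y$ in $x$ vanishes, which says that
\[
 s(1-u)=\frac{x^2f''(x)}{f(x)}\le u^2.
\]
Thus $(s+u)^2\ge u^2+su\ge s$, and $\partial_{\gamma_j}\log Y=1/(s+u)\le s^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
Let $\gamma\ge s\one$ coordinatewise. By the stability of $P$, the polynomial $t\mapsto Y(a(s),s\one+t(\gamma-s\one))$ is real-rooted. It is positive for $t\ge0$, so its logarithm is concave there. Lemma~\ref{lem:hole} now gives
\begin{equation}\label{eq:tangent}
 \log Y(a(s),\gamma)\le\log Y_*(s)+s^{-1/2}\sum_j(\gamma_j-s).
\end{equation}
In particular, $\log Y_*(s')\le\log Y_*(s)+n(s'-s)s^{-1/2}$ for $s'>s$. As in the envelope arguments of~\cite{DJ,KLM}, we sum this inequality over finer and finer partitions of $[s_0,s]$. This gives $\log Y_*(s)\le\log Y_*(s_0)+2n\sqrt s$. Since $Y_*(s_0)\le Y(\one,s_0\one)\to c$ as $s_0\downarrow0$, we obtain
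\[
 \log Y_*(s)\le\log c+2n\sqrt s.
\]
Now take $\gamma=s\beta$ in~\eqref{eq:tangent} and use~\eqref{eq:Yroots}.
\end{proof}

\section{A convex upper bound of low degree}\label{sec:surrogate}

Fix an integer $k\ge2$, and put $m=4k-3$.

\begin{theorem}\label{thm:surrogate}
In time $\poly(k)$ one can compute a polynomial $q$ of degree $m$, with rational coefficients of absolute value $2^{O(k)}$, that has the following property. For every positive $n\times n$ matrix $C$, the function
\[
 \Phi(\theta)=\sum_{i=1}^nq\bigl(\lambda_i(w_\theta)\bigr)-\sum_{v\in V}\theta_v,
 \qquad (w_\theta)_{uv}=C_{uv}e^{\theta_u+\theta_v},
\]
is convex on $\R^V$, and
\[
 \log\per C\le\inf\Phi\le\log\per C+\frac{37n}k.
\]
\end{theorem}

The next lemma collects what we need to know about $q$.

\begin{lemma}\label{lem:kernel}
There are a nonnegative polynomial $\omega$ and a polynomial $q$, with the degree, coefficients, and construction time stated in Theorem~\ref{thm:surrogate}, such that the functions
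\[
 g(\lambda)=q(\lambda)-\log\lambda,\qquad
 g_0(\lambda)=\int_0^1\omega(\rho)\log_+(\rho/\lambda)\,d\rho
\]
satisfy the following for all $\lambda>0$.
\begin{enumerate}
\item[(a)] $q(\lambda)=q(0)+\int_0^\infty\omega(\rho)\log_+(\lambda/\rho)\,d\rho$, and $q(1)=0$.
\item[(b)] $g(\lambda)\ge0$, and $g(\lambda)=g_0(\lambda)$ if $\lambda\le1$.
\item[(c)] $g_0(\lambda)\le\log\bigl(1+38/(k^2\lambda)\bigr)$.
\item[(d)] $\lambda^m\le8^m+2^{m+2}k^8g(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:surrogate}]
Write $\lambda_i=\lambda_i(w_\theta)$. Since $\prod_i\lambda_i=e^{\sum_v\theta_v}\per C$, we have
\begin{equation}\label{eq:gap}
 \Phi(\theta)=\log\per C+\sum_ig(\lambda_i),
\end{equation}
and (b) gives the lower bound.

For $\rho>0$ we have $\mu_C(t\sqrt\rho\,e^{-\theta})=e^{-\sum_v\theta_v}\prod_i(\rho t^2-\lambda_i)$. By~\eqref{eq:jensen},
\[
 J_{\mu_C}\bigl(\tfrac12(\log\rho)\one-\theta\bigr)=n\log\rho-\sum_v\theta_v+\sum_i\log_+(\lambda_i/\rho).
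\]
Theorem~\ref{thm:convexity} shows that $\sum_i\log_+(\lambda_i/\rho)$ is convex in $\theta$. Integrating against $\omega$ and using (a), we see that $\Phi$ is convex.

For the upper bound, apply Theorem~\ref{thm:scaling} to $p(x)=\prod_i(Cx)_i$ with $s=152/k^2$. For the resulting point $a$, set
\[
 d_j=\frac{a_j\partial_jp(a)}{p(a)}=\sum_i\frac{C_{ij}a_j}{(Ca)_i},\qquad
 \beta_j=1+d_j,\qquad b=\beta/a,\qquad w_{ij}=\frac{C_{ij}}{(Ca)_i\,b_j}.
\]
By the product rule, $\partial^Sp(a)/(b^Sp(a))$ is the total $w$-weight of the matchings whose set of covered columns is $S$. Hence the roots of $w$ are the numbers $\lambda_i(a,b)$. The row sums of $w$ are at most $1$ because $\beta_j\ge1$, and the column sums are $d_j/\beta_j\le1$. By~\eqref{eq:HL}, the roots of $w/4$ lie in $(0,1]$.

The matrix $w/4$ equals $w_\theta$ for some $\theta$. Since $\sum_j\beta_j=2n$, parts (b) and (c) and Theorem~\ref{thm:scaling} give
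\[
 \sum_ig\bigl(\lambda_i(w)/4\bigr)\le\sum_i\log\left(1+\frac{152}{k^2\lambda_i(a,b)}\right)
 \le\frac{3\sqrt{152}\,n}k\le\frac{37n}k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Let $T_k$ be the Chebyshev polynomial of degree $k$, and set
\[
 F(\rho)=\frac{1-T_k(1-2\rho)}{2\rho},\qquad I=\int_0^1F^4,\qquad
 \omega=\frac{F^4}I,\qquad q(\lambda)=\int_1^\lambda\frac1u\int_0^u\omega(\rho)\,d\rho\,du.
\]
Here $F$ is a polynomial of degree $k-1$, so $q$ is a polynomial of degree $m$. Exchanging the order of integration gives (a). Since $\int_0^1\omega=1$, we also get
\begin{equation}\label{eq:g}
 g(\lambda)=\int_1^\lambda\frac1u\int_1^u\omega(\rho)\,d\rho\,du=\int_1^\lambda\omega(\rho)\log(\lambda/\rho)\,d\rho,
\end{equation}
which proves (b).

We have $F(\sin^2\vartheta)=\sin^2(k\vartheta)/\sin^2\vartheta$. Thus $0\le F(\rho)\le\min\{k^2,1/\rho\}$ on $[0,1]$. For $0\le\vartheta\le\pi/(2k)$ we have $\sin(k\vartheta)\ge(2k/\pi)\sin\vartheta$, and $\sin(\pi/(2k))\ge1/k$. So $F\ge(2k/\pi)^2$ on $[0,k^{-2}]$. Consequently,
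\[
 (2/\pi)^8k^6\le I\le k^8,\qquad
 \int_0^1\rho F(\rho)^4\,d\rho\le\int_0^{k^{-2}}k^8\rho\,d\rho+\int_{k^{-2}}^\infty\rho^{-3}\,d\rho=k^4.
\]
The probability density $\omega$ on $[0,1]$ therefore has mean at most $(\pi/2)^8k^{-2}\le38k^{-2}$. Part (c) follows from $\log_+x\le\log(1+x)$ and Jensen's inequality. The coefficients of $T_k(1-2\rho)$ are integers of absolute value $2^{O(k)}$, so the lower bound on $I$ gives the claimed size of the coefficients of $q$. The construction clearly takes time $\poly(k)$.

Finally, the roots of $F$ lie in $[0,1]$ and its leading coefficient is $\pm4^{k-1}$. So $|F(\rho)|\ge(2\rho)^{k-1}$ for $\rho\ge2$. For $\lambda\ge8$, we restrict the last integral in~\eqref{eq:g} to $[\lambda/4,\lambda/2]$ and obtain
\[
 g(\lambda)\ge\frac\lambda4\cdot\frac{(\lambda/2)^{m-1}}{k^8}\cdot\log2\ge\frac{(\lambda/2)^m}{4k^8}.
\]
This proves (d).
\end{proof}

\section{Power sums of the roots}\label{sec:powers}

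To evaluate $\Phi$, we need the power sums $\Sigma_j(w)=\sum_i\lambda_i(w)^j$ for $j\le m$.

\begin{theorem}\label{thm:powers}
Let $w$ be a positive rational matrix with $\deg_w(v)\le1$ for all $v$. Let $m\ge1$ and $0<\eta\le1$. Then $\Sigma_1(w),\dots,\Sigma_m(w)$ can be computed deterministically to additive error $\eta$ in $2^{O(m)}\poly(n,1/\eta)$ operations.
\end{theorem}

\subsection{The deletion recursion}

In this subsection $w$ is any positive matrix. For $U\subseteq V$ and $v\notin U$, expand
\[
 \frac{Z_{G-U-v}(-tw)}{Z_{G-U}(-tw)}=\sum_{j\ge0}r_j(U,v)\,t^j.
\]
For $H=G-U$, sorting matchings by the partner of $v$ gives
\[
 Z_H(-tw)=Z_{H-v}(-tw)-t\sum_{u\in V(H)}w_{uv}Z_{H-v-u}(-tw).
\]
Dividing by $Z_H(-tw)$ and comparing coefficients, we get $r_0=1$ and
\begin{equation}\label{eq:recursion}
 r_j(U,v)=\sum_{i+l=j-1}r_i(U,v)\sum_{u\notin U\cup\{v\}}w_{uv}\,r_l(U\cup\{v\},u)\qquad(j\ge1).
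\end{equation}
A matching $M$ leaves $n-|M|$ vertices of $V_1$ uncovered, so $\sum_{v\in V_1}Z_{G-v}(-tw)=(n-t\,\frac d{dt})Z_G(-tw)$. After division by $Z_G(-tw)$, the right side becomes $\sum_i(1-t\lambda_i(w))^{-1}$. The same holds for $V_2$, and hence
\begin{equation}\label{eq:trace}
 \Sigma_j(w)=\sum_{v\in V_1}r_j(\varnothing,v)=\sum_{v\in V_2}r_j(\varnothing,v).
\end{equation}
It follows that $\Sigma_j$ is a homogeneous polynomial of degree $j$ in $w$ with nonnegative coefficients. Keeping only the terms with $l=0$ in~\eqref{eq:recursion} also shows that
\begin{equation}\label{eq:degree}
 \deg_w(v)^j\le\Sigma_j(w)\qquad(v\in V).
\end{equation}

\subsection{Rounding the recursion}

We work with multilinear polynomials in variables $(z_u)_{u\in V}$, multiplied according to the rule $z_u^2=z_u$. Let $f(U)$ be the value of $f$ at the indicator vector of $U$, and let $\|f\|$ be the sum of the absolute values of its coefficients. This norm is submultiplicative, and it does not increase when a variable is set to $1$.

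For $\tau>0$, let $[f]_\tau$ be obtained by rounding each coefficient of $f$ toward zero to a multiple of $\tau$. Then $\|[f]_\tau\|\le\|f\|$, and $[f]_\tau$ has at most $\|f\|/\tau$ terms. Only $2^{|U|}$ monomials are nonzero at $U$, so
\begin{equation}\label{eq:rounding}
 \bigl|[f]_\tau(U)-f(U)\bigr|\le2^{|U|}\tau.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
Let $\tau$ be the largest power of two not exceeding $\eta/(32^mn)$. For $v\in V$ put $f_{0,v}=1$, and for $j=1,\dots,m$ compute
\[
 f_{j,v}=\Biggl[\,\sum_{i+l=j-1}f_{i,v}\sum_uw_{uv}(1-z_u)\,f_{l,u}\big|_{z_v=1}\Biggr]_\tau.
\]
Let $C_j\le4^j$ be the Catalan numbers, so that $C_j=\sum_{i+l=j-1}C_iC_l$. Since $\deg_w(v)\le1$, induction gives $\|f_{j,v}\|\le2^jC_j\le8^j$ and $0\le r_j(U,v)\le C_j$. Each $f_{j,v}$ thus has at most $8^m/\tau=2^{O(m)}n/\eta$ terms. We store only the nonzero terms and round by binary search, so the computation takes $2^{O(m)}\poly(n,1/\eta)$ operations. The stored coefficients have $O(m+\log(n/\eta))$ bits.

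Let $\xi_j$ be the maximum of $|f_{j,v}(U)-r_j(U,v)|$ over $v\notin U$ and $|U|\le m-j$. For such $U$, the expression inside the brackets evaluates to the right side of~\eqref{eq:recursion} with each $r$ replaced by the corresponding $f$. The arguments that occur satisfy $|U|\le m-i$ and $|U\cup\{v\}|\le m-l$. By~\eqref{eq:rounding}, we have $\xi_0=0$ and
\[
 \xi_j\le2^m\tau+\sum_{i+l=j-1}\bigl(8^l\xi_i+8^i\xi_l\bigr).
\]
Since $1+2\sum_{i<j}8^{j-1-i}16^i\le1+16^j/4\le16^j$ for $j\ge1$, induction gives $\xi_j\le16^j2^m\tau\le\eta/n$. By~\eqref{eq:trace}, the number $\sum_{v\in V_1}f_{j,v}(\varnothing)$ is within $\eta$ of $\Sigma_j(w)$.
\end{proof}

\section{The algorithm}\label{sec:algorithm}

Algorithm~\ref{alg:main} has two subroutines. \textsc{Normalize} replaces $A$ by a positive rational matrix with short entries, and \textsc{Minimize} approximates the infimum in Theorem~\ref{thm:surrogate}.

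\begin{algorithm}[htbp]
\caption{Approximating the permanent}\label{alg:main}
\begin{algorithmic}[1]
\Require $A\in\R_{\ge0}^{n\times n}$ and $0<\eps\le1$.
\Ensure $Q$ as in Theorem~\ref{thm:main}.
\State Set $k=\lceil80/\eps\rceil$. If $n<k$, \Return $\per A$, computed by Ryser's formula~\cite{Ryser}.
\State Test by bipartite matching whether $\per A=0$, and if so \Return $0$.
\State $(S,C)\gets\Call{Normalize}{A}$ \Comment{Lemma~\ref{lem:normalize}}
\State $\widehat F\gets\Call{Minimize}{C,k}$ \Comment{Lemma~\ref{lem:minimize}}
\State Find an integer $N$ with $\widehat F\le N\log2\le\widehat F+1$, and \Return $2^N/S$.
\end{algorithmic}
\end{algorithm}

\subsection{\textsc{Normalize}}

This step is a small variation on~\cite[Lemma~4.1]{DJ}.

\begin{lemma}\label{lem:normalize}
Given $A$ with $n\ge2$ and $\per A>0$, one can compute in strongly polynomial time a number $S>0$ and a rational matrix $C$ such that
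\[
 S\per A\le\per C\le2S\per A,\qquad\per C\ge n^{-2n}.
\]
The entries of $C$ lie in $(0,n^{-2}]$ and have bit length $O(n\log n)$.
\end{lemma}

\begin{proof}
The strongly polynomial procedure of~\cite[Section~3.1]{LSW} scales the columns of $A$ so that, for some permutation $\sigma$, the entry in position $(i,\sigma(i))$ is largest in row $i$ for every $i$. Dividing each row by that entry gives $B\in[0,1]^{n\times n}$ with $\per B=S_0\per A\ge1$, where $S_0>0$ is known.

Let $\tau$ be the largest power of two not exceeding $1/(n\cdot n!)$. Replace each entry of $B$ by the least positive multiple of $\tau$ which is at least that entry. The entries remain at most $1$, so the permanent grows by at most $n\cdot n!\,\tau\le1\le\per B$. Divide the new matrix by $n^2$ to obtain $C$, and put $S=n^{-2n}S_0$.
\end{proof}

\subsection{\textsc{Minimize}}

\begin{lemma}\label{lem:minimize}
Let $C$ be as in Lemma~\ref{lem:normalize}, let $k\ge2$, and let $\Phi$ be as in Theorem~\ref{thm:surrogate}. A rational number $\widehat F$ with $\inf\Phi\le\widehat F\le\inf\Phi+1$ can be computed deterministically in $2^{O(k)}n^{O(1)}$ bit operations.
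\end{lemma}

The subroutine is a coordinate search which evaluates $\Phi$ by Theorem~\ref{thm:powers}. The details are in Appendix~\ref{app:search}.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n<k$, then Ryser's formula takes at most $2^kn^{O(1)}$ operations. So assume that $n\ge k$ and $\per A>0$. By Theorem~\ref{thm:surrogate} and Lemma~\ref{lem:minimize},
\[
 \per C\le2^N\le e^{37n/k+2}\per C.
\]
By Lemma~\ref{lem:normalize}, the output $Q=2^N/S$ satisfies
\[
 \per A\le Q\le e^{37n/k+3}\per A\le e^{40n/k}\per A\le e^{\eps n/2}\per A\le(1+\eps)^n\per A.
\]
Since $|\widehat F|=O(n\log n)$, a rational approximation to $\log2$ suffices to find $N$, and $2^N$ has polynomial bit length. The bounds on operations and bit lengths now follow from the two lemmas.
\end{proof}

\section{Coefficients of stable polynomials}\label{sec:stable}

A general stable polynomial has no rows to rescale, so we control its large roots differently. We add a small multiple of the capacity objective of~\cite{Gurvits}. Whenever the roots may be too large for the polynomial $q$ to apply, this term supplies a direction of descent.

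Let $p$ be as in Section~\ref{sec:scaling}, and write
\[
 a=e^\theta,\qquad\lambda_i(\theta)=\lambda_i(e^\theta,e^{-\theta}),\qquad
 d_j(\theta)=\frac{a_j\partial_jp(a)}{p(a)}.
\]

\begin{lemma}\label{lem:barrier}
If $d_j(\theta)\le\Delta$ for all $j$, then $\lambda_i(\theta)\le2\Delta+2$ for all $i$.
\end{lemma}

\begin{proof}
Call a point $z$ \emph{good} for a real stable polynomial $f$ if $f>0$ on $z+\R_{\ge0}^n$ and $(\partial_jf/f)(z)\le\frac12$ for all $j$. The barrier lemmas of~\cite[Section~5]{MSS} show that if $z$ is good for $f$, then $z+2\mathbf e_j$ is good for the real stable polynomial $(1-\partial_j)f$. The point $2\Delta\one$ is good for $f(x)=p(a_1x_1,\dots,a_nx_n)$. Hence $(2\Delta+2)\one$ is good for $\prod_j(1-\partial_j)f$. By~\eqref{eq:roots}, the value of this polynomial at $t\one$ is $p(a)\prod_i(t-\lambda_i(\theta))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
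Set
\[
 r=\lceil12/\eps\rceil,\qquad s=r^{-2},\qquad D=2r^2+2,\qquad\Lambda=2D+4,\qquad k=13r^2,
\]
so that $38\Lambda/k^2\le s$. Let $m$, $q$, and $g_0$ be as in Section~\ref{sec:surrogate}. If $n<k$, we compute $c(p)=\sum_{S\subseteq[n]}(-1)^{n-|S|}p(\sum_{j\in S}\mathbf e_j)$ exactly. Assume that $n\ge k$.

\smallskip
\noindent\emph{Positive coefficients.}
Let $\nu=2^{-L-n-1}n^{-2}$ and $\widetilde p(x)=p\bigl(x+\nu(\sum_jx_j)\one\bigr)$. This polynomial is stable, and all its coefficients in degree $n$ are at least $\nu^n$. The coefficients of $\widetilde p-p$ are nonnegative, and their sum is $((1+n\nu)^n-1)p(\one)\le2^{-n}$. So $c=c(\widetilde p)$ lies in $[c(p),c(p)+2^{-n}]$.

Below we compute $\widehat F$ with
\begin{equation}\label{eq:goal}
 \log c\le\widehat F\le\log c+3n/r+1.
\end{equation}
Choose an integer $N$ with $\widehat F\le N\log2\le\widehat F+1$. If $c(p)=0$, then $2^N\le e^{5n/r}2^{-n}<1$. If $c(p)\ge1$, then $c(p)\le2^N\le e^{6n/r}c(p)\le(1+\eps)^nc(p)$. We therefore return $2^N$ if $N\ge0$, and $0$ otherwise. From now on, $p$ denotes $\widetilde p$.

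\smallskip
\noindent\emph{The objective.}
Define
\[
 \Gamma(\theta)=\log p(e^\theta)-\sum_j\theta_j,\qquad
 \Phi_0(\theta)=\log c+\sum_ig_0\bigl(\lambda_i(\theta)/\Lambda\bigr),\qquad
 \Psi=(1-s)\Phi_0+s\Gamma.
\]
The function $\Gamma$ is convex, at least $\log c$, and has partial derivatives $d_j-1$. By~\eqref{eq:jensen}, \eqref{eq:product}, and~\eqref{eq:P},
\[
 J_P\bigl(\tfrac12(\log\rho)\one+\theta,\ \tfrac12(\log\rho)\one-\theta\bigr)
 =\log c+\sum_i\log_+\bigl(\rho/\lambda_i(\theta)\bigr)\qquad(\rho>0).
\]
Theorem~\ref{thm:convexity} and the definition of $g_0$ show that $\Phi_0$ is convex, and hence so is $\Psi$.

Lemma~\ref{lem:kernel}(c), \eqref{eq:Yroots}, and~\eqref{eq:Y} give
\begin{equation}\label{eq:compare}
 \log c\le\Phi_0(\theta)\le\log Y(e^\theta,s\one),\qquad
 \Gamma(\theta)\le\log Y(e^\theta,s\one)+n\log(1/s).
\end{equation}
By Theorem~\ref{thm:scaling} with $\beta=\one$, and since $s\log(1/s)\le\sqrt s$, we have $\log c\le\inf\Psi\le\log c+3n/r$. So~\eqref{eq:goal} follows once we know $\inf\Psi$ up to $1$. For this we verify the hypotheses of Lemma~\ref{lem:search} with $K=(n^mL)^\kappa$, where $\kappa$ is a large absolute constant.

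\smallskip
\noindent\emph{Hypotheses (i) and (ii).}
We have $\Psi(0)\le\log p(\one)+n\log(n+1)$ and $\log c\ge n\log\nu$. Thus $\Psi(0)-\log c=O(n(L+n))$, which gives (i). If $\Psi(\theta)\le\Psi(0)$, then $\Gamma(\theta)=O(n(L+n)/s)$. The monomials $x_j^n$ of $p$ show that
\[
 \Gamma(\theta)\ge n\log\nu+\sum_j\bigl(\max_l\theta_l-\theta_j\bigr).
\]
Since $\Psi$ is invariant under adding multiples of $\one$, this gives (ii).

\smallskip
\noindent\emph{Hypothesis (iii).}
At a lattice point $\theta$, the vector $a$ is rational. For $|S|\le m$, we can compute $\partial^Sp(a)$ exactly by interpolation from $(n+1)^{|S|}$ values of $p$. Let $\alpha$ be a random exponent vector with law $p_\alpha a^\alpha/p(a)$. Then $d_j=\mathbb E\alpha_j$, and the partial derivatives of $d_j$ are covariances of variables taking values in $[0,n]$. As the step size $\delta$ is at most $n^{-2}$, each $d_j$ changes by at most $1$ along a step.

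Suppose first that $d_j(\theta)\ge D$ for some $j$. By~\eqref{eq:Y} and~\eqref{eq:compare}, $\Phi_0(\theta-t\mathbf e_j)\le\log Y(e^\theta,s\one)+t$ for all $t\ge0$. The left side is convex in $t$, so its slope never exceeds $1$. The step to $\theta-\delta\mathbf e_j$ therefore increases $\Phi_0$ by at most $\delta$, while it decreases $\Gamma$ by at least $(D-2)\delta=2\delta/s$. Hence it decreases $\Psi$ by at least $\delta\ge\xi$, and we return this neighbor.

Otherwise, Lemma~\ref{lem:barrier} shows that all $\lambda_i\le\Lambda$ along every step from $\theta$. There, Lemma~\ref{lem:kernel}(b) and~\eqref{eq:product} give
\[
 \Psi=\Gamma+(1-s)\Bigl(n\log\Lambda+\sum_iq(\lambda_i/\Lambda)\Bigr).
\]
By~\eqref{eq:roots}, the $l$th elementary symmetric function of the $\lambda_i$ is
\[
 E_l=\sum_{|S|=l}\frac{a^S\partial^Sp(a)}{p(a)}=\mathbb E\sum_{|S|=l}\alpha^S.
\]
By Newton's identities, $\sum_iq(\lambda_i/\Lambda)$ is a polynomial in $E_1,\dots,E_m$. It has weighted degree at most $m$, where $E_l$ has weight $l$, and the absolute values of its coefficients sum to at most $2^{O(m)}n$. So we can evaluate it exactly, and evaluate $\Psi$ to error $\xi$, in time $\poly(K)$. Finally, $E_l$ and its first two derivatives in any coordinate are at most $n^{l+2}$ in absolute value. Hence the second derivatives of $\Psi$ along the steps are at most $n^{O(m)}\le K$.

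The search takes time $\poly(K)=n^{O(\eps^{-2})}L^{O(1)}$.
\end{proof}

\appendix
\section{Numerical optimization}\label{app:search}

Both algorithms use the same coordinate search. Given an integer $K\ge1$, put
\[
 T=24K^2,\qquad\delta=\log(1+1/T),\qquad\xi=K/T^2,
\]
so that $1/(2T)\le\delta\le1/T$. The search moves on the lattice $\delta\Z^N$, where $e^\theta$ is rational. The \emph{neighbors} of $\theta$ are the points $\theta\pm\delta\mathbf e_v$.

\begin{lemma}\label{lem:search}
Let $\Psi:\R^N\to\R$ be convex, and let $\Omega=\{\theta:\Psi(\theta)\le\Psi(0)\}$. Assume the following.
\begin{enumerate}
\item[(i)] $\Psi(0)\le\inf\Psi+K$.
\item[(ii)] For all $\theta,\theta'\in\Omega$ there is $\theta''$ with $\Psi(\theta'')=\Psi(\theta')$ and $\|\theta''-\theta\|_1\le K$.
\item[(iii)] A subroutine, given $\theta\in\Omega\cap\delta\Z^N$, returns either a neighbor at which $\Psi$ is smaller by at least $\xi$, or rational estimates of $\Psi$ at $\theta$ and all its neighbors with errors at most $\xi$. In the second case, $\Psi$ is smooth along each segment $[\theta-\delta\mathbf e_v,\theta+\delta\mathbf e_v]$, with second derivative at most $K$.
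\end{enumerate}
Then $T^2+1$ calls to the subroutine suffice to find $\widehat F$ with $\inf\Psi\le\widehat F\le\inf\Psi+1$. Every call is at a point $\delta z$ with $\|z\|_1\le T^2$.
\end{lemma}

\begin{proof}
Start at $\theta=0$. If the subroutine returns a neighbor, move there. If it returns estimates, move to a neighbor whose estimate is more than $3\xi$ below the estimate at $\theta$, and stop if there is none. Each move lowers $\Psi$ by at least $\xi$. So we remain in $\Omega$ and make at most $K/\xi=T^2$ moves.

At the final point, $\Psi(\theta\pm\delta\mathbf e_v)\ge\Psi(\theta)-5\xi$ for all $v$. Taylor's theorem gives $\delta|\partial_v\Psi(\theta)|\le5\xi+K\delta^2/2\le6\xi$, and hence $|\partial_v\Psi(\theta)|\le12K/T$. A convex function is differentiable at any point where all its partial derivatives exist. By convexity and (ii), we get $\Psi(\theta)\le\inf\Psi+12K^2/T=\inf\Psi+\frac12$. Let $\widehat F$ be the estimate at $\theta$ plus $\xi$, and note that $2\xi\le\frac12$.
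\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:minimize}]
Call a quantity \emph{moderate} if its absolute value is at most $2^{O(k)}n^{O(1)}$. We apply Lemma~\ref{lem:search} to $\Phi$ with $K=(2^kn)^\kappa$, where $\kappa$ is a large absolute constant. Writing $q(\lambda)=\sum_jq_j\lambda^j$, we have
\begin{equation}\label{eq:expand}
 \Phi(\theta)=nq_0+\sum_{j=1}^mq_j\Sigma_j(w_\theta)-\sum_v\theta_v.
\end{equation}

\smallskip
\noindent\emph{Hypothesis (i).}
The roots of $C$ sum to $\sum_{u,v}C_{uv}\le1$. By Lemma~\ref{lem:kernel}(a), $q$ is increasing with $q(1)=0$, so $\Phi(0)\le0$. Also $\inf\Phi\ge\log\per C\ge-2n\log n$.

\smallskip
\noindent\emph{Hypothesis (ii).}
Let $\theta\in\Omega$. By~\eqref{eq:gap}, $\sum_ig(\lambda_i(w_\theta))\le2n\log n$, so Lemma~\ref{lem:kernel}(d) shows that $\Sigma_m(w_\theta)$ is moderate. By~\eqref{eq:degree}, all entries of $w_\theta$ are moderate. The entries of $C$ are at least $2^{-O(n\log n)}$, so $\theta_u+\theta_v\le B$ for all edges $uv$, with $B\ge0$ moderate. On the other hand,
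\[
 \sum_v\theta_v=\sum_iq(\lambda_i(w_\theta))-\Phi(\theta)\ge nq_0.
\]
Every edge of $G$ lies in a perfect matching, so $\theta_u+\theta_v\ge nq_0-(n-1)B$. Thus all the sums $\theta_u+\theta_v$ are moderate.

The function $\Phi$ is unchanged if we add a constant on $V_1$ and subtract it on $V_2$. If we use this to make one coordinate zero, then all coordinates become moderate. This proves (ii).

\smallskip
\noindent\emph{Hypothesis (iii).}
For $j\le m$ we have $\Sigma_j\le n+\Sigma_m$. Recall that $\Sigma_j$ has degree $j$ and nonnegative coefficients. Changing one coordinate of $\theta$ by at most $1$ therefore multiplies it by at most $e^j$, and $0\le\partial_v^2\Sigma_j(w_\theta)\le j^2\Sigma_j(w_\theta)$. So along every step from a point of $\Omega$, the power sums $\Sigma_1,\dots,\Sigma_m$ and the second derivative of $\Phi$ are moderate. None of the bounds so far depends on $\kappa$, so all of them are at most $K$ when $\kappa$ is large.

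It remains to estimate $\Phi$ at a point $\theta=\delta z$ which lies in $\Omega$ or is a neighbor of a point of $\Omega$. The weights $(w_\theta)_{uv}=C_{uv}(1+1/T)^{z_u+z_v}$ are rational, with $\poly(K)$ bits. Let $\Lambda=\max\{1,\max_v\deg_{w_\theta}(v)\}$. By~\eqref{eq:degree}, $\Lambda^m$ is moderate. Apply Theorem~\ref{thm:powers} to $w_\theta/\Lambda$ with
\[
 \eta=\frac{\xi}{2\Lambda^m\bigl(1+\sum_j|q_j|\bigr)},
\]
and use $\Sigma_j(w_\theta)=\Lambda^j\Sigma_j(w_\theta/\Lambda)$. This gives the middle sum in~\eqref{eq:expand} to error $\xi/2$. The Taylor series of $\log(1+1/T)$ gives the last sum to the same error. Each estimate takes $\poly(K)$ bit operations, and so does the whole search.
\end{proof}

\end{document}
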